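\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\mult}{mult}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{An a priori bound for the number of singularities in 3d Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of singularities of a 3d Ricci flow through singularities in terms of the elapsed time and the volume of the normalized initial metric. The only exceptions come from closed tubes, where no such bound holds. We also show that a neck singularity of order $k$ breaks up under perturbation into at most $k-1$ singularities, at most $k/2$ of them spherical. As a consequence of this analysis, Perelman's ancient ovals never occur as blowup limit of a single flow.
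\end{abstract}
\maketitle

\section{Introduction}

Perelman's ancient ovals \cite[Section 1.4]{Per2} are Ricci flows on $S^3$ that come out of the round cylinder at time $-\infty$ and end in a round point. By work of Brendle \cite{Bre} and Brendle-Daskalopoulos-Sesum \cite{BDS} they are, up to quotients, the only 3-dimensional $\kappa$-solutions that are not solitons. Choi-Haslhofer \cite{CH} showed that they arise as blowup limits of a 3d Ricci flow through singularities precisely when spherical singularities accumulate, and left open whether this can happen. In this note, we replace their criterion by an estimate. We bound the number of all singularities, spherical or not, uniformly over all initial metrics of bounded geometry. Along the way, we rule out the ovals as blowup limits.\\

We work with the singular Ricci flows of Kleiner-Lott \cite{KL1}, which are unique by Bamler-Kleiner \cite{BK}. Such a flow is a smooth space-time $\M$ with time-slices $(\M_t,g_t)$ and a time vector field, whose maximal integral curves are called worldlines. The initial manifold $M=\M_0$ is always assumed to be closed, connected, oriented and normalized. The last condition means that $|\mathrm{Rm}|\leq 1$ and that unit balls have at least half the Euclidean volume, and it can be achieved by scaling.

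We call $p\in\M_t$ \emph{$\delta$-cylindrical} if there is an immersion $\phi:S^2\times(-\delta^{-1},\delta^{-1})\to\M_t$ with $p\in\phi(S^2\times\{0\})$, such that $R(p)\phi^\ast g_t$ is $\delta$-close in $C^{\lfloor 1/\delta\rfloor}$ to $2g_{S^2}+dz^2$. Using immersions takes care of quotient necks. A \emph{$\delta$-tube} is a compact component of a time-slice all of whose points are $\delta$-cylindrical. A \emph{neck worldline} is a worldline $\gamma$ ending at a time $T<\infty$, such that $\gamma(t)$ is $\delta(t)$-cylindrical with $\delta(t)\to 0$ as $t\nearrow T$. There are two kinds of \emph{singular points} at time $T$:
\begin{itemize}
\item A \emph{spherical singularity} is a compact component that shrinks to a round point at time $T$. We allow all spherical space forms. Its worldlines are the worldlines through this component.
\item A \emph{neck singularity} is an equivalence class of neck worldlines ending at time $T$, where $\gamma\sim\gamma'$ if $d_t(\gamma(t),\gamma'(t))=O(\sqrt{T-t})$.
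\end{itemize}
We will check that every singular time, i.e. every time near which the curvature is unbounded, carries a singular point. We say that a singular point \emph{descends from a $\delta$-tube} if one of its worldlines passes through a $\delta$-tube.

Given a neck singularity $x$ at time $T$ with worldline $\gamma$, let $\ell_\eta(t)$ be the largest radius $\ell\leq 1$ such that $|(T-t)R-1|\leq\eta$ on $B_t(\gamma(t),\ell)$. We will show that there is some $k\in\{2,3,\ldots,\infty\}$, called the \emph{order} of $x$, such that for all small $\eta>0$ we have
\begin{equation}\label{eq_order}
\ell_\eta(t)=(T-t)^{1/k+o(1)}\qquad (t\nearrow T).
\end{equation}
The \emph{multiplicity} is defined by $\mult(x)=k-1$ for neck singularities and by $\mult(x)=1$ for spherical singularities. Our main result is the following.

\begin{theorem}\label{thm_bound}
Let $\M$ be a 3d Ricci flow through singularities whose normalized initial manifold $M$ has volume at most $V$, and let $T<\infty$. Count its singular points in $[0,T]$ with multiplicity.
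\begin{enumerate}
\item If neither $S^2\times S^1$ nor $\RP^3\#\RP^3$ is a connected summand of $M$, then their number is at most $N(V,T)<\infty$. If $M$ is a spherical space form, the bound depends only on $V$.
\item For arbitrary $M$ and any $\delta>0$, at most $N(V,T,\delta)<\infty$ of them do not descend from a $\delta$-tube.
\end{enumerate}
\end{theorem}

Tubes are a genuine exception: on $S^2\times S^1$ and $\RP^3\#\RP^3$ even the number of singular points of finite multiplicity admits no such bound (Proposition \ref{prop_sharp}). Theorem \ref{thm_bound} rests on the following version of the theorem of Choi-Haslhofer, in which the flow is allowed to vary and the singularities are counted. The notions of convergence are explained in Section \ref{sec_prelim}.

\begin{theorem}\label{thm_semi}
Suppose that $\M^i\to\M$. Then every sequence of singular points of $\M^i$ at bounded times subconverges to a singular point of $\M$. If pairwise distinct singular points $x_i^1,\ldots,x_i^m$ of $\M^i$ converge to $x$, then for large $i$ we have
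\begin{equation}\label{eq_semi}
\mult(x_i^1)+\ldots+\mult(x_i^m)\leq\mult(x).
\end{equation}
An ancient oval is a blowup limit of the sequence $\M^i$ exactly when, along a subsequence, spherical singularities of $\M^i$ converge to a neck singularity $x$ of $\M$. If $x$ has order $k$, then at most $k/2$ distinct spherical singularities of $\M^i$ converge to $x$.
\end{theorem}

Singularities of infinite order only occur on \emph{collapsing tubes}. These are compact components that evolve smoothly until some time $T$, are $\delta(t)$-tubes with $\delta(t)\to0$, and satisfy $(T-t)R\to1$ uniformly (Proposition \ref{prop_tube}). Taking $\M^i=\M$ we thus settle the question from \cite{CH} for these flows.

\begin{cor}\label{cor_ovals}
In a bounded time interval, a 3d Ricci flow through singularities has only finitely many spherical singularities, neck singularities of finite order, collapsing tubes, and singular times. Every blowup limit is a soliton. In particular, Perelman's ancient ovals do not occur as blowup limit.
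\end{cor}

Let us compare this with earlier work. Kleiner-Lott \cite{KL2} proved that the singular times have Minkowski dimension at most $1/2$, and Fang-Li \cite{FL} obtained rectifiability and volume estimates for singular sets. In rotational symmetry necks can be counted by Sturm's theorem \cite{AK}, and there is a family of degenerate neckpinches indexed by $k\geq3$ \cite{AIK}. Such polynomial profiles are familiar from the semilinear heat equation \cite{HV}. For mean curvature flow, Daniels-Holgate-Hershkovits-Sz\'ekelyhidi \cite{DHS} proved finiteness of the singular set for generic initial surfaces. The closest work is the very recent paper of Fang-Han-Wang \cite{FHW}, who proved the analogue of Corollary \ref{cor_ovals} for a fixed mean-convex flow with neck and spherical singularities.\\

Our treatment of a single neck has the same outline as theirs. We extend the neck holomorphically in the axial variable, compare each cross-section with a product solution, and shrink the complex domain just enough to keep the solution small. For Ricci flow this needs a gauge, which has neutral modes, cf. \cite{BL}. The hardest scenario, in which the domains shrink slowly to a point, is excluded in \cite{FHW} by solving an equation backwards in time. We use the three circles theorem instead. To count singularities uniformly, we follow a cluster of singular points of nearby flows until it separates. At that moment the squared radius is modelled on a polynomial of degree at most $k$, and the singular points sit at its critical points.

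Finally, we point out that $N$ is obtained by compactness and is not explicit, and that we do not address whether the bounds $k-1$ and $\lfloor k/2\rfloor$ are always attained.

\section{Notation and preliminaries}\label{sec_prelim}

Throughout, all times lie in a fixed bounded interval, on which constants may depend. We use the following known facts.
\begin{itemize}
\item The scalar curvature is bounded below and proper on $\M_{\leq T}$. Every singular Ricci flow is a limit of Ricci flows with surgery \cite{KL1,BK}. In particular, every compact component of a time-slice is a connected summand of $M$.
\item If the initial metrics of $\M^i$ converge smoothly, then a subsequence converges to a singular Ricci flow $\M$ \cite[Theorem 1.3 and Section 5]{KL1}. Here, $\M^i\to\M$ means smooth convergence of the metrics and time vector fields under time-preserving diffeomorphisms, whose domains and ranges contain the sets $\{R\leq A,\,t\leq A\}$ for every $A$ and large $i$.
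\item If $p_i\in\M^i$ and $R(p_i)\to\infty$, then the flows based at $p_i$ and rescaled by $R(p_i)$ subconverge smoothly to a $\kappa$-solution, on its maximal time interval (see \cite[Section 5]{KL1} and \cite[Lemmas 3.4 and 3.5]{Lai}). We call this a \emph{blowup limit}. The nonflat blowup limits in \cite{CH} are of this form, since the convergence there is locally smooth.
\item Every $\kappa$-solution is the Bryant soliton, or is covered by a shrinking sphere, a shrinking cylinder, or Perelman's ancient oval \cite{Bre,BDS}. In the last three cases we call it \emph{round}, \emph{cylindrical}, or \emph{an oval}. All but the cylindrical ones have positive sectional curvature.
\item A compact component of positive curvature shrinks to a round point \cite{Ham}.
\end{itemize}

Perelman's oval is $O(3)\times\mathbb{Z}_2$-symmetric, and the points of its equator become cylindrical as $t\to-\infty$ \cite{Per2,ABDS}. We need the following consequence. For every $\eta>0$ there is a $\delta>0$, such that for $p$ on the equator of an oval we have
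\begin{equation}\label{eq_oval}
\lambda_{\min}(\mathrm{Ric}(p))\leq\delta R(p)\quad\Longrightarrow\quad R\geq(1-\eta)R(p)\ \text{ on the time-slice of }p.
\end{equation}
Indeed, for small $\delta$ the time is very negative. A limit based at spatial minima of $R$, at times tending to $-\infty$, is not the Bryant soliton, where $\inf R=0$. It is not compact either, since it would then contain a limit of equators. So it is cylindrical. Hence both $1/R_{\min}$ and the value of $1/R$ at the equator have time derivative tending to $-1$, and their ratio tends to $1$.

Next, observe that at $\delta$-cylindrical points we have
\begin{equation}\label{eq_ode}
\partial_tR^{-1}=-1+O(\delta).
\end{equation}
In particular, $(T-t)R\to1$ along neck worldlines. The following lemma is a variant of the neck stability theorem \cite[Theorem 6.1]{KL1}.

\begin{lemma}\label{lem_back}
For every small $\delta>0$ there are $\eta>0$ and $Q<\infty$ with the following property. If $p$ is $\eta$-cylindrical and $R(p)\geq Q$, then its worldline extends backwards until $R=Q$, and is $\delta$-cylindrical along this segment.

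Consequently, if $\M^i\to\M$, and $p_i\in\M^i_{t_i}$ is $\eta_i$-cylindrical with $\eta_i\to0$, $R(p_i)\to\infty$ and $t_i\to T$, then the worldlines of $p_i$ subconverge, on some interval $[T-\sigma,T)$, to a neck worldline of $\M$ ending at time $T$.
\end{lemma}

\begin{proof}
By \eqref{eq_ode} and properness, the worldline extends backwards as long as it is $2\delta$-cylindrical. So if the first assertion fails, there are $\eta_i$-cylindrical points $p_i$ with $\eta_i\to0$, and earlier points $p_i'$ on their worldlines with $R(p_i')\to\infty$, such that $p_i'$ is not $\delta$-cylindrical, but the segment from $p_i'$ to $p_i$ is $2\delta$-cylindrical. Take a blowup limit at $p_i'$. By \eqref{eq_ode} the rescaled segments have duration at most $2$. If the $p_i$ subconverge to a point of the limit, then the Ricci tensor has a zero eigenvalue there. Otherwise, the limit becomes singular in finite time, and its base worldline stays $3\delta$-cylindrical until then. In both cases the limit is cylindrical, contrary to the choice of $p_i'$. The second assertion follows from the first one and \eqref{eq_ode}.
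\end{proof}

Let $x_i$ be singular points of $\M^i$ at times $T_i$. We call a sequence of worldlines $\gamma_i$ of $x_i$ \emph{central} if the following holds whenever $0<T_i-t_i\to0$: the points $\gamma_i(t_i)$ are defined for large $i$, their curvature tends to infinity, and every blowup limit at them is cylindrical, round, or an oval based at its equator. If $\M^i\to\M$ and $x$ is a singular point of $\M$ at time $T$, then we write $x_i\to x$ if $T_i\to T$ and some central sequence converges to a worldline of $x$ on some interval $[T-\sigma,T)$.

\begin{lemma}\label{lem_central}
If $\M^i\to\M$, then every sequence of singular points $x_i$ of $\M^i$ subconverges to a singular point of $\M$. An oval is a blowup limit of the sequence if and only if, along a subsequence, spherical singularities converge to a neck singularity.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_back} any sequence of neck worldlines is central and subconverges to a neck worldline. So let $x_i$ be spherical. Following \cite{CH}, we consider the largest spherical scale. Namely, let $r_i$ be maximal such that during $(T_i-r_i^2,T_i)$ the worldlines of $x_i$ form a compact component with $0<\max\sec\leq2\min\sec$. On this interval, $R$ is comparable to $(T_i-t)^{-1}$ by the maximum principle.

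If $r_i$ is bounded below, then any choice of worldlines is central, with round limits. Moreover, the components subconverge to a pinched compact component of $\M$ that becomes extinct at time $\lim T_i$. So $x_i$ subconverges to a spherical singularity, and cannot converge to a neck singularity.

If $r_i\to0$, then by properness the component persists slightly before time $T_i-r_i^2$, and equality holds in the pinching condition at that time. The corresponding blowup limit is compact and not round, hence an oval. Choose worldlines $\gamma_i$ converging to a worldline on its equator, and let $0<T_i-t_i\to0$. If $(T_i-t_i)/r_i^2$ tends to zero or to a positive number, then the blowup limit at $\gamma_i(t_i)$ is round or is this oval, respectively. If the ratio tends to infinity, then the limit is cylindrical, by Lemma \ref{lem_back} applied at very negative times of the oval. So $\gamma_i$ is central, and by the same lemma it subconverges to a neck worldline.

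Conversely, if an oval is a blowup limit, then the approximating components end in spherical singularities. These satisfy $r_i\to0$, since the oval is not pinched at very negative times.
\end{proof}

\section{The proofs}

After setting up holomorphic charts on necks, we establish two propositions. The first one counts singular points near a neck of finite order, and the second one shows that a neck of infinite order is part of a collapsing tube.

\subsection{Holomorphic charts}

Let $\bar g(\tau)=2(1-\tau)g_{S^2}+dz^2$ for $0\leq\tau\leq\tau_1:=1-\mu^{-1}$, where $\mu\geq64$ will be fixed shortly. Set $\bar g=\bar g(0)$ and fix $\alpha\in(0,1)$. The Ricci-DeTurck flow with this background and with a forcing term $F$ has the form
\begin{equation}\label{eq_rdt}
\partial_\tau g=g^{ab}\bar\nabla_a\bar\nabla_bg+\mathcal{Q}(g,\bar\nabla g)+F.
\end{equation}
Here $\mathcal{Q}$ is rational and has no explicit dependence on $z$, so the equation makes sense for complex tensors. Its linearization at $\bar g(\tau)$ is the Lichnerowicz heat equation. Let $X$ be the space of complex symmetric 2-tensors of class $C^{2+\alpha,1+\alpha/2}$ on $S^2\times\R\times[0,\tau_1]$. By Schauder theory and the inverse function theorem, if $g(0)-\bar g$ is small in $C^{2,\alpha}$ and $F$ is small in $C^{\alpha,\alpha/2}$, then there is a unique solution close to $\bar g(\tau)$ in $X$. It depends holomorphically on the data. Two such solutions satisfy
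\begin{equation}\label{eq_weight}
\Big\|\frac{g-g'}{\cosh z}\Big\|_X\leq C\Big\|\frac{g(0)-g'(0)}{\cosh z}\Big\|_{C^{2,\alpha}}+C\Big\|\frac{F-F'}{\cosh z}\Big\|_{C^{\alpha,\alpha/2}}.
\end{equation}
This is because $g-g'$ solves a small perturbation of the linearized equation, and conjugating by $\cosh z$ only adds bounded terms of lower order.

Let $B$ be the Banach space of complex symmetric 2-tensors of $S^2\times\R$ along $S^2\times\{0\}$ of class $C^{2,\alpha}$. We view metrics on $S^2\times I$ as maps $I\to B$. Let $\Lambda:B\to B$ multiply the spherical block by $\mu$ and the mixed block by $\mu^{1/2}$. This is the effect of rescaling the metric by $\mu$ and the variable $z$ by $\mu^{1/2}$. For $G\in B$ near $\bar g$ set $\Phi(G)=\Lambda g(\tau_1)$, where $g$ is the $z$-independent solution with $g(0)=G$ and $F=0$.

For small $w\in\mathbb{C}$ and $q=(b,\xi)\in\mathbb{C}\times\mathbb{C}^3$ define
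\[
E(w,q)=2(1+w)\frac{1-\xi\cdot\xi}{(1-\xi\cdot\omega)^2}\,g_{S^2}+(1+b)\,dz^2\qquad(\omega\in S^2).
\]
For real parameters this is a round cylinder, pulled back by a M\"obius transformation, and its DeTurck vector field vanishes. Hence $\Phi(E(w,q))=E(\mu w,q)$, first for real and then for complex parameters. Let $B_s\subset B$ be the $L^2$-orthogonal complement of $g_{S^2}$, $\omega_ig_{S^2}$ and $dz^2$. Writing
\[
G=E(w,q)+h,\qquad h\in B_s,
\]
defines holomorphic coordinates $(w,q,h)$ on a neighborhood of $\bar g$ in $B$.

In the time variable $-\frac12\log(1-\tau)$, the $z$-independent Lichnerowicz heat equation decouples, cf. \cite{Bre}. The spherical trace part, spherical tracefree part, mixed part and $dz^2$-part evolve by the operators $\Delta$, $\Delta-4$, $\Delta-1$ and $\Delta$ on the unit sphere. On $B_s$ their spectra are bounded above by $-6$, $-4$, $-2$ and $-2$, respectively. Taking $\Lambda$ and parabolic smoothing into account, we get $\|D\Phi(\bar g)|_{B_s}\|\leq C\mu^{-1/2}$ with a universal constant. We now fix $\mu$ such that this is at most $1/8$. Then the coordinates $(w',q',h')$ of $\Phi(G)$ satisfy $(w',q')=(\mu w,q)+O(\|h\|)$ and $\|h'\|\leq\frac14\|h\|$ for $G$ near $\bar g$.

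We also need a localized solution operator. For $D\geq2$ let $\chi_D$ be a cutoff function with uniformly bounded derivatives, equal to $1$ on $[1-D,D-1]$ and supported in $[-D,D]$. Suppose $G$ is a holomorphic map from the disc $\D(z,2D)\subset\mathbb{C}$ to a small neighborhood of $\bar g$ in $B$. Solve \eqref{eq_rdt} with $F=0$ and $g(0)=\bar g+\chi_D\,(G(z+\cdot)-\bar g)$, and set
\[
\mathcal{P}_DG(z)=\Lambda g(\tau_1)|_{S^2\times\{0\}}.
\]
This is holomorphic in $z$, and uniformly Lipschitz in $G$ for the supremum norm on $\D(z,2D)$. Cauchy's estimates and \eqref{eq_weight} give $\mathcal{P}_DG(z)=\Phi(G(z))+O(D^{-1})$. Hence the coordinates of $G(z)$ and of $\mathcal{P}_DG(z)$ are related by
\begin{equation}\label{eq_step}
(w',q')=(\mu w,q)+O(\|h\|+D^{-1}),\qquad\|h'\|\leq\tfrac14\|h\|+CD^{-1}.
\end{equation}

For small constants $\lambda,\eps>0$, to be fixed in the next lemma, consider the convex lens
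\[
\Omega=\bigcup_{-1<y<1}\D\big(y,\lambda(1-|y|)\big).
\]
Note that $L\Omega+\D(0,\lambda d)\subset(L+d)\Omega$, and that $y+L\Omega\subset(L+|y|)\Omega$ for real $y$. A \emph{neck map} of scale $r$ and length $L$ is a smooth immersion $\phi:S^2\times(-L,L)\to\M_t$, together with $G=r^{-2}\phi^\ast g_t:(-L,L)\to B$. We call it \emph{small} if $G$ extends holomorphically to $L\Omega$ with $\sup\max(|w|,|q|,\|h\|)<4\eps$.

\begin{lemma}\label{lem_step}
There are $\lambda,\eps,r_\ast>0$ and a positive decreasing function $\delta(L)$ with the following property. Let $\phi$ be a neck map at time $t$ with $L\geq10$, such that
\[
\text{(i) $\phi$ is small and $r<r_\ast$,}\qquad\text{or}\qquad\text{(ii) $\|G-\bar g\|_{C^{2,\alpha}}+r<\delta(L)$.}
\]
Then there is a neck map $\phi'$ at time $t+\tau_1r^2$, of scale $\mu^{-1/2}r$ and length $L'=\mu^{1/2}(L-8)$, such that $G'$ extends to a holomorphic map from $L'\Omega$ into a fixed small neighborhood of $\bar g$. Each point $\phi'(\omega',z')$ lies on the worldline of a point $\phi(\omega,z)$ with $|z-\mu^{-1/2}z'|<1$, and all $(\omega,z)$ with $|z|\leq L-9$ occur in this way. In case (i) we have
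\begin{equation}\label{eq_local}
\|G'(\mu^{1/2}z)-\mathcal{P}_DG(z)\|\leq Ce^{-D}\qquad\text{whenever }\D(z,2D)\subset(L-8)\Omega,
\end{equation}
so \eqref{eq_step} also applies to $G'(\mu^{1/2}z)$. In case (ii), for fixed $L$, we have $\sup\|G'-\bar g\|\to0$ as $\|G-\bar g\|_{C^{2,\alpha}}+r\to0$.
\end{lemma}

\begin{proof}
We first fix the gauge. Pull back the rescaled flow by $\phi$ along worldlines. We claim that the result is defined for $|z|\leq L-2$ and $\tau\leq\tau_1$, and is as close to $\bar g(\tau)$ in $C^{2+\alpha,1+\alpha/2}$ as we wish, uniformly in $L$, if $\eps$, $r_\ast$ and $\delta(L)$ are small. Note that $G$ is $C^{2,\alpha}$-close to $\bar g$ for $|z|\leq L-1$, in case (i) by Cauchy's estimates. Since the claim is local, it suffices to consider a sequence of pieces of fixed length with $G\to\bar g$ and $r\to0$. The blowup limit is then cylindrical. By the transformation law for Christoffel symbols the immersions subconverge in $C^{3,\alpha}$ to a local isometry into it. The claim follows.

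Now interpolate between this flow and $\bar g(\tau)$ in the region $L-4\leq|z|\leq L-3$, to get metrics $\hat g(\tau)$ on $S^2\times\R$. By the implicit function theorem, the harmonic map heat flow from $\hat g(\tau)$ to the cylinder, starting at the identity, has a solution $\Theta_\tau$ close to the identity in $C^{3+\alpha,(3+\alpha)/2}$. Then $g=(\Theta_\tau)_\ast\hat g$ is close to $\bar g(\tau)$ in $X$, and solves \eqref{eq_rdt} with a small forcing term $F$ supported in $|z|\geq L-5$. We obtain $\phi'$ from $\phi\circ\Theta_{\tau_1}^{-1}$ by following worldlines and rescaling $z$. This gives the assertion about worldlines.

To extend $g$ holomorphically we use Angenent's parameter trick \cite{Ang}. Choose a smooth function $\vartheta$ with $(L-8-|z|)_+\leq\vartheta\leq(L-6-|z|)_+$, with $|\vartheta'|\leq1$, and with universally bounded higher derivatives. Consider case (i). For real $|\nu|<\lambda$, the $B$-valued function $g_\nu(z,\tau)=g(z+\nu\vartheta(z),\tau)$ solves \eqref{eq_rdt} with the same $F$, but with $\partial_z$ replaced by $(1+\nu\vartheta')^{-1}\partial_z$. The equation and its initial data make sense for complex $|\nu|<\lambda$, and the initial data are small by Cauchy's estimates. The linearization is an $O(\lambda)$-perturbation of the previous one, so it is invertible, uniformly in $L$, once $\lambda$ is fixed small enough. We then choose $\eps$ and $r_\ast$ so small that the inverse function theorem gives a small solution $g_\nu$, holomorphic in $\nu$. By uniqueness it is the above one for real $\nu$. Thus $g$ extends holomorphically to every disc $\D(z,\lambda\vartheta(z))$, and remains small there. These extensions agree on overlaps and cover $(L-8)\Omega$.

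By analytic continuation the extension solves the unforced equation on horizontal segments. For $z$ as in \eqref{eq_local}, the tensor $\bar g(\tau)+\chi_D\,(g(z+\cdot,\tau)-\bar g(\tau))$ therefore solves \eqref{eq_rdt} with a small forcing term supported outside $(1-D,D-1)$. So \eqref{eq_weight} yields \eqref{eq_local}.

In case (ii) we use $g(z+\nu\tau\tau_1^{-1}\vartheta(z),\tau)$ instead. The initial data no longer depend on $\nu$, and the equation acquires a first order term whose coefficient is bounded in terms of $L$. The linearization is still invertible, with bounds depending on $L$, and the same argument applies.
\end{proof}

We call an application of case (i) a \emph{step}, and use two more operations. A \emph{restriction} passes to a smaller lens $y+\tilde L\Omega$ with $y$ real, and moves $y$ to the origin. A \emph{normalization} applies the change of scale, the dilation in $z$ and the M\"obius transformation that take $E(w_0,q_0)$ to $\bar g$, where $(w_0,q_0)$ are the coordinates at $z=0$. It changes $r$ and $L$ by factors $1+O(|w_0|+|q_0|)$. It acts on $B$ by a uniformly bounded linear map that preserves the family $E$. Hence, at corresponding points, the new coordinates satisfy
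\begin{equation}\label{eq_norm}
\begin{gathered}
\tilde w=\frac{w-w_0}{1+w_0}+O(\|h\|),\qquad\tilde q=q+O(|w_0|+|q_0|+\|h\|),\\
|\tilde w(0)|+|\tilde q(0)|+\sup\|\tilde h\|\leq C_0\sup\|h\|.
\end{gathered}
\end{equation}

A \emph{chart} is a small neck map obtained from the output of case (ii) by finitely many steps, restrictions and normalizations. The reason for this definition is that charts persist under perturbation. Namely, if $\M^i\to\M$, then
\begin{equation}\label{eq_persist}
\text{every chart in $\M$ is a limit of charts in $\M^i$,}
\end{equation}
in the sense that times, scales, lengths and immersions converge, $L_i\leq L$, and $\sup_{L_i\Omega}\|G_i-G\|\to0$. To see this, perform the same operations in $\M^i$ on slightly smaller lenses. Their hypotheses are open conditions, and on the real axis they depend continuously on the data. The holomorphic extensions are uniformly bounded, so they converge locally uniformly by Vitali's theorem.

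The \emph{position} of $\phi(\omega,z)$ is $\zeta=z/L$. Here we always keep track of a chosen preimage, and carry it along with each operation. The \emph{error} of a chart is $e=\sup\|h\|+L^{-1/2}$. By Cauchy's estimates, for positions in a compact subset of $(-1,1)$ we have
\begin{equation}\label{eq_curv}
r^2R=(1+w)^{-1}+O(e),\qquad r^2\lambda_{\min}(\mathrm{Ric})=O(e).
\end{equation}
Given charts whose scales and errors tend to zero, the functions $w$ and $q$ of $\zeta\in\Omega$ subconverge by Montel's theorem. We call the limit of $w$ a \emph{profile}.

Let $x$ be a neck singularity at time $T$ with worldline $\gamma$. Consider all profiles $w$ of charts at times $t_i\nearrow T$ in which the position of $\gamma(t_i)$ tends to $0$. This condition does not depend on the choice of $\gamma$. Let $k(x)$ be the least vanishing order of $w-w(0)$ at $0$ among them, with $k(x)=\infty$ if they are all constant. We set $\mult(x)=k(x)-1$. Corollary \ref{cor_finite} and Proposition \ref{prop_tube} will show that $k(x)$ is the order from \eqref{eq_order}.

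\subsection{Necks of finite order}

\begin{prop}\label{prop_count}
Let $x_i^1,\ldots,x_i^m$ be pairwise distinct singular points of $\M^i$, at times $T_i^l$ and with central worldlines $\gamma_i^l$. Consider charts in $\M^i_{t_i}$ with a nonconstant profile $w_\infty$. Suppose that for all $l$ we have $0<T_i^l-t_i\to0$, and that the position of $\gamma_i^l(t_i)$ tends to the same $\zeta_0\in(-1,1)$. Let $k$ be the vanishing order of $w_\infty-w_\infty(\zeta_0)$ at $\zeta_0$, and let $u\in\{0,1,2\}$ be the number of sides of $\zeta_0$ on which this function is locally positive. Then $k\geq2$, and for large $i$ we have
\[
\sum_{l=1}^m\mult(x_i^l)\leq k-1,\qquad2\,\#\{l:x_i^l\text{ is spherical}\}\leq k-u.
\]
\end{prop}

\begin{proof}
We use induction on $m$, and may freely pass to subsequences. Fix $n$ with $(2\mu^{-n})^{1/k}\leq\lambda^{k+1}/8$ and $4^{-n}C_0\leq1/2$. For any chart write
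\[
w(\zeta)=w(0)+P(\zeta)+H(\zeta),\qquad P=\sum_{j=1}^kP_j\zeta^j,\qquad H=O(\zeta^{k+1}),
\]
and set $|P|=\sum|P_j|$ and $\hat e=e+|w(0)|+|q(0)|$. Restrict the given charts to a lens of small fixed relative size centered at $\gamma_i^1(t_i)$, and normalize. This achieves $\hat e\to0$ and
\begin{equation}\label{eq_box}
|P|=\eps',\qquad\sup_\Omega|H|\leq\eps',\qquad\sup_\Omega|q|\leq\eps,
\end{equation}
where $\eps'=\eps_i'$ converges to a number in $(0,\mu^{-n}\eps/4)$. Moreover, $P_k$ has the sign $\sigma\in\{\pm1\}$ of the leading coefficient of $w_\infty-w_\infty(\zeta_0)$. Below, constants may depend on $k$, $n$ and $\lim\eps_i'$.\\

\emph{The iteration.} Suppose a chart centered at $\gamma_i^1$ satisfies \eqref{eq_box}, and $\hat e$ is small. Perform $n$ steps, restricting each time to a lens where \eqref{eq_step} holds with $D=L^{1/2}$. Then restrict to the lens centered at $\gamma_i^1$ of size $a\leq1/2$ relative to the original one, and normalize. We call this a \emph{cycle}. By \eqref{eq_step}, \eqref{eq_norm} and Cauchy's estimates the new chart satisfies
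\begin{equation}\label{eq_cycle}
\begin{gathered}
(w',q')(\zeta)=(\mu^nw,q)(a\zeta)+O(\hat e),\\
|w'(0)|+|q'(0)|+\sup\|h'\|\leq\tfrac12\sup\|h\|+O(L^{-1/2}),\\
r'=(1+O(\hat e))\mu^{-n/2}r,\qquad L'=(1+O(\hat e))\,a\mu^{n/2}L,
\end{gathered}
\end{equation}
where primes refer to the new chart. Positions of worldlines transform by
\begin{equation}\label{eq_pos}
\zeta'=a^{-1}\big(\zeta+O(L^{-1})\big).
\end{equation}
The quantity $|P'|$ is continuous in $a$, tends to zero as $a\to0$, and exceeds $\eps'$ for $a=1/2$. We choose $a$ such that $|P'|=\eps'$. Then $\mu^na\geq1/2$ and $\mu^na^k\leq2$, so $a\leq\lambda^{k+1}/8$. The Schwarz lemma on $\D(0,\lambda)$ gives $\sup|q'|\leq\eps/2+O(\hat e)$ and
\begin{equation}\label{eq_tail}
\sup|H'|\leq\mu^n(a/\lambda)^{k+1}\sup|H|+O(\hat e)\leq\tfrac12\sup|H|+O(\hat e).
\end{equation}
Hence \eqref{eq_box} is preserved. Also, if $-\eps'/2\leq\sigma P_k<0$, then the lower coefficients contribute at least $\eps'/2$ to $|P|$. This forces $\mu^na^{k-1}\leq3$, and thus $\mu^na^k\leq1/2$. So, as long as $\sigma P_k\geq-\eps'/2$, the negative parts satisfy
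\begin{equation}\label{eq_sign}
(\sigma P_k')_-\leq\tfrac12(\sigma P_k)_-+O(\hat e).
\end{equation}

For each large $i$ we repeat cycles, and stop as soon as $L<L_\ast$ or some $\gamma_i^l$ has position $|\zeta|\geq\mu^{-n}/8$. Here $L_\ast$ is a large constant. Let $L_i^{\min}$ be the infimum of the lengths of the charts produced, including the last one. Then $L_i^{\min}\geq\mu^{-n/2}L_\ast/4$, and \eqref{eq_cycle} gives inductively that all these charts satisfy
\begin{equation}\label{eq_err}
\hat e\leq o(1)+C(L_i^{\min})^{-1/2}\qquad(i\to\infty).
\end{equation}
So for large $L_\ast$ the iteration is well defined, all positions lie in $[-\frac12,\frac12]$, and $\sigma P_k\geq-\eps'/2$ throughout.

By \eqref{eq_box} and Montel's theorem, there is a $c=c(k,\lambda)>0$ such that in all these charts
\begin{equation}\label{eq_osc}
\max_{[-1/2,1/2]}|w-w(0)|\geq c\eps'.
\end{equation}
If $k=1$, or if $k=2$ and $\sigma=1$, then this holds even without absolute values. Indeed, in these cases $|P_1|\geq\eps'/2$ or $P_2\geq\eps'/2$, and $|H(\zeta)|\leq\eps'(|\zeta|/\lambda)^{k+1}$. So it suffices to evaluate at a small fixed $|\zeta|$ with $P_1\zeta\geq0$.\\

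\emph{Case 1: $L_i^{\min}$ is bounded.} Choose charts of bounded length, and take a blowup limit at their centers. By \eqref{eq_curv} and \eqref{eq_osc}, if $L_\ast$ is large, the limit is neither round nor cylindrical. By centrality it is an oval based at its equator. Hence all $\gamma_i^l$ pass through one compact component of positive curvature. So $m=1$ and $x_i^1$ is spherical. Moreover, \eqref{eq_oval} and \eqref{eq_curv} show that $w-w(0)<c\eps'$ on $[-\frac12,\frac12]$, provided $L_\ast$ is large. This excludes $k=1$ and $(k,u)=(2,2)$. In all other cases $k-u\geq2$, as required.\\

\emph{Case 2: $L_i^{\min}\to\infty$ and $m=1$.} Fix a large $i$. The iteration never stops. This forces $k\geq2$, since $L'\leq L/2$ for $k=1$. The scales tend to zero, so the times tend to $T_i^1$, and by \eqref{eq_curv} the singularity is not spherical. Thus $\gamma_i^1$ is a neck worldline. Now \eqref{eq_osc} shows that $L\to\infty$ along the iteration, and \eqref{eq_cycle} and \eqref{eq_tail} give $\hat e\to0$ and $H\to0$. We obtain a profile which is a nonconstant polynomial of degree at most $k$. Hence $k(x_i^1)\leq k$.\\

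\emph{Case 3: $L_i^{\min}\to\infty$ and $m\geq2$.} We first show that the iteration stops. Otherwise, as in Case 2, all $\gamma_i^l$ are neck worldlines ending at the same time. By \eqref{eq_cycle} and \eqref{eq_pos}, once $|L\zeta|$ exceeds a certain constant it keeps increasing, and $|\zeta|$ at least doubles in each cycle. So $|L\zeta|$ stays bounded for all these worldlines. This means that they are equivalent, contrary to our assumption.

The initial positions tend to zero, so by \eqref{eq_pos} the number of cycles tends to infinity with $i$. By \eqref{eq_tail}, \eqref{eq_sign} and \eqref{eq_err}, the last charts have as profile a nonconstant real polynomial $P$ of degree $d\leq k$, with $\sigma P_k\geq0$. The limiting positions of the worldlines in these charts are not all equal. We group the worldlines by limiting position and apply the induction hypothesis to each group. In particular, each group sits at a critical point of $P$.

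Let $(k_j,u_j)$, $1\leq j\leq J$, be the data of all real critical points of $P$. The total multiplicity is at most $\sum(k_j-1)\leq d-1\leq k-1$. Next, let $u_\infty$ be the number of ends of $\R$ at which $P\to+\infty$. Since $P$ is monotone between consecutive critical points, we have $\sum u_j=J-1+u_\infty$. So twice the number of spherical singularities is at most
\[
\sum_j(k_j-u_j)\leq d-u_\infty\leq k-u.
\]
The last inequality is clear for $d\leq k-2$. For $d=k-1$ it holds because $|u-u_\infty|=1$ by parity. For $d=k$ it holds because $\sigma P_k>0$ implies $u_\infty=u$. This completes the induction.
\end{proof}

\begin{cor}\label{cor_finite}
Let $x$ be a neck singularity of $\M$ with $k=k(x)<\infty$. Then $k\geq2$ and \eqref{eq_order} holds. If $\M^i\to\M$ and pairwise distinct singular points $x_i^1,\ldots,x_i^m$ converge to $x$, then for large $i$ inequality \eqref{eq_semi} holds and at most $k/2$ of them are spherical.
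\end{cor}

\begin{proof}
Take charts in $\M$ whose profile realizes $k(x)$. By \eqref{eq_persist} and a diagonal argument there are charts in $\M^i$ with the same profile, which satisfy the assumptions of Proposition \ref{prop_count} with $\zeta_0=0$. This gives the last assertion.

Now apply the proposition to the constant sequence $x_i^1=x$. We get $k\geq2$, and we are in Case 2. Its iteration yields charts at times $t_j\nearrow T$ with $r_j^2=(1+o(1))(T-t_j)$. Each of their profiles is a polynomial of degree at most $k$ that vanishes to order at least $k(x)$, and so equals $\pm\eps'\zeta^k$. Hence $\mu^na^k\to1$, and \eqref{eq_cycle} gives $r_jL_j=(T-t_j)^{1/k+o(1)}$. By \eqref{eq_curv} all blowup limits at points of position $|\zeta|\leq1/2$ are cylindrical. So for $t\in[t_j,t_{j+1}]$ the worldlines of these points satisfy
\[
R^{-1}=T-t\pm\eps'\zeta^kr_j^2+o(r_j^2).
\]
For each small $\eta$ it follows that $\ell_\eta(t)$ is comparable to $r_jL_j$, which proves \eqref{eq_order}.
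\end{proof}

\subsection{Necks of infinite order}

\begin{prop}\label{prop_tube}
If $k(x)=\infty$, then the worldlines of $x$ lie in a collapsing tube.
\end{prop}

\begin{proof}
Let $\gamma$ be a worldline of $x$, ending at time $T$. By assumption, Montel's theorem and \eqref{eq_curv}, for every $a<1$ the charts of scale $\sqrt{T-t}$ centered at $\gamma(t)$ satisfy
\begin{equation}\label{eq_flat}
\sup_{\zeta\in a\Omega}|w|\to0\qquad\text{as }e\to0\text{ and }t\to T.
\end{equation}

\emph{Part 1: a sequence of lenses.} Fix a small $e_0>0$, and set $e_j=2^{-j}e_0$ and $D_j=1/e_j$. For any $t_0$ close enough to $T$, case (ii) of Lemma \ref{lem_step} gives a chart centered at $\gamma(t_0)$, of scale $\sqrt{T-t_0}$ and length $\rho_0=D_0^2$, with $\|G-\bar g\|\leq e_0$. Using steps and restrictions only, we construct charts of scale $\sqrt{T-t_j}$ at the times $t_j=T-\mu^{-j}(T-t_0)$.

We describe them in a common coordinate $y$, which in the $j$-th chart equals $\mu^{-j/2}z$ up to translation. So the $j$-th chart is given by a holomorphic map $G_j=(w_j,q_j,h_j)$ on a lens
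\[
U_j=y_j+\rho_j\Omega,
\]
where $\gamma(t_j)$ lies over $y_j$. During the $j$-th step the $y$-coordinate of a worldline changes by at most $\mu^{-j/2}$. In particular, $y_j\to y_\infty$ with $|y_j-y_\infty|\leq2\mu^{-j/2}$. We write $\mathcal{P}_j$ for $\mathcal{P}_{D_j}$ in this coordinate.

We will maintain
\[
\rho_j\geq2^{-j}\rho_0,\qquad|w_j|\leq\eps,\qquad|q_j|\leq\eps,\qquad\|h_j\|\leq Ce_j.
\]
Since $\mu\geq64$, the first inequality shows that the length is at least $D_j^2$. So the error is $O(e_j)$, and $\mathcal{P}_jG(y)$ only depends on $G$ in $\D(y,2e_j\rho_j)$. For a suitable constant $C_1$, formulas \eqref{eq_step} and \eqref{eq_local} with $D=D_j$ hold on $y_{j+1}+(1-C_1e_j)\rho_j\Omega$, and the $2e_j\rho_j$-neighborhood of this lens lies in $U_j$. We set $\rho_{j+1}=a_j\rho_j$, where $a_j\leq1-C_1e_j$ is maximal such that $|w_{j+1}|\leq\eps$ on $U_{j+1}$. If $e_0$ and $T-t_0$ are small, then \eqref{eq_flat} and \eqref{eq_step} give $a_j\geq1/2$. The bounds for $h_j$ and $q_j$ follow by iterating \eqref{eq_step}. So the construction continues forever, and \eqref{eq_flat} yields
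\begin{equation}\label{eq_slow}
a_j\to1,\qquad w_j(y_\infty)\to0.
\end{equation}

\emph{Part 2: the lenses do not shrink to a point.} We claim that $1-a_j\leq j^{-2}$ for all large $j$. Suppose that $1-a_m>m^{-2}$ for some very large $m$. We will show that $\rho_j$ then decays exponentially, contradicting \eqref{eq_slow}. The idea is to propagate a growth bound for $w_j$ by the three circles theorem. This needs conformal discs rather than lenses, so we approximate $G_j$ on such discs using the operators $\mathcal{P}_j$.

Let $\psi:\D(0,\rho_m)\to U_m$ be a conformal bijection with $\psi(0)=y_\infty$, and set $W_s=\psi(\D(0,s))$. The distortion theorem for convex maps gives $|\psi'|\geq|\psi'(0)|/4\geq\lambda/8$. Together with the Schwarz lemma, this yields a constant $K=K(\lambda)\geq1$ such that for $j\geq m$ and $s\leq\rho_m$ we have
\begin{equation}\label{eq_K}
W_s\subset U_j\ \text{ if }s\leq\rho_j/K,\qquad U_j\subset W_s\ \text{ if }s\geq K\rho_j.
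\end{equation}
For holomorphic $f$ put $|f|_s=\sup_{W_s}|f|$. Then $\log|f|_s$ is convex in $\log s$. Hence, for any $N>0$, the ratio
\[
\beta(f,s)=|f|_{s\exp(-1/N)}\big/|f|_s
\]
can only increase when $s$ decreases.

By maximality of $a_m$ we have $\sup_{U_{m+1}}|w_{m+1}|=\eps$. So $|w_m|\geq\eps/(2\mu)$ at some point of $y_m+(1-\frac12m^{-2})\rho_m\Omega$. The hyperbolic density of $U_m$ is at most $2/\mathrm{dist}(\cdot,\partial U_m)$, so this point has hyperbolic distance $O(\log m)$ from $y_\infty$. It therefore lies in $W_{s_m}$, where $s_m=(1-m^{-C_2})\rho_m$ and $C_2=C_2(\lambda)$. Set $N=\lceil m^{C_2+1}\rceil$. Since $|w_m|\leq\eps$ on $U_m$, convexity gives
\begin{equation}\label{eq_start}
|w_m|_{s_m}\geq\eps/(2\mu),\qquad\beta(w_m,s_m)\geq(2\mu)^{-1/m}\geq3/4.
\end{equation}

Divide the indices into periods $[n,n+N^2]$, where $n=m,m+N^2,m+2N^2,\ldots$. At the start of a period we set $\hat G_n=G_n$ on $W_{s_n}$, where $s_m$ is as above and $s_n=\rho_n/(2K)$ for $n>m$. Within the period we define
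\[
\hat G_{j+1}=\mathcal{P}_j\hat G_j\quad\text{on }W_{s_j^-},\qquad s_j^-=(1-e_j^{1/2})s_j,
\]
and let $s_{j+1}\leq s_j^-$ be maximal with $|\hat w_{j+1}|_{s_{j+1}}\leq2\eps$. We call $j$ \emph{active} if $s_{j+1}<s_j^-$, in which case $|\hat w_{j+1}|_{s_{j+1}}=2\eps$. Set $A_m=\eps/(2\mu)$, and $A_n=2^{-\lceil N\log(40K^2)\rceil}\eps$ for $n>m$. We show by induction that the construction is well defined, and that
\begin{equation}\label{eq_ind}
\frac{\rho_j}{4K}\leq s_j\leq20K\rho_j,\qquad|\hat w_j|_{s_j}\geq A_n,\qquad\beta(\hat w_j,s_j)\geq\frac12.
\end{equation}

(a) \emph{Approximation.} By the lower bounds for $s_j$ and $|\psi'|$, the $2e_j\rho_j$-neighborhood of $W_{s_j^-}$ lies in $W_{s_j}$. So $\hat G_{j+1}$ is defined, and \eqref{eq_step} gives
\[
\hat w_{j+1}=\mu\hat w_j+O(e_j),\qquad|\hat q_{j+1}|\leq2\eps,\qquad\|\hat h_{j+1}\|\leq Ce_{j+1}.
\]
Iterating \eqref{eq_local} and the Lipschitz bound for $\mathcal{P}_j$ from the start of the period, we get
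\begin{equation}\label{eq_compare}
\|\hat G_{j+1}-G_{j+1}\|\leq C^{N^2}e^{-D_n}\leq e_{j+1}\qquad\text{on }U_{j+1}\cap W_{s_j^-}.
\end{equation}
The last inequality holds because $D_n\geq2^n$ and $n\geq m$, while $N$ is polynomial in $m$.

(b) \emph{Radii.} By \eqref{eq_compare} we have $|\hat w_{j+1}|\leq3\eps/2$ on $U_{j+1}\cap W_{s_j^-}$. So if $j$ is active, then $s_{j+1}\geq\rho_{j+1}/K$ by \eqref{eq_K}. The inactive indices together decrease $s_j/\rho_j$ by a factor of at most $2$. This proves the lower bound for $s_{j+1}$.

Next, \eqref{eq_slow}, \eqref{eq_compare} and the Schwarz lemma give $|\hat w_{j+1}|\leq\eps/2$ on $W_{s_{j+1}/10}$. If $a_j<1-C_1e_j$, then $\sup_{U_{j+1}}|w_{j+1}|=\eps$, so $U_{j+1}\not\subset W_{s_{j+1}/10}$, and thus $s_{j+1}\leq10K\rho_{j+1}$. The remaining indices together increase $s_j/\rho_j$ by a factor of at most $2$. This proves the upper bound.

(c) \emph{Amplitude.} If $j$ is inactive, then $s_{j+1}\geq e^{-1/N}s_j$, and hence
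\[
|\hat w_{j+1}|_{s_{j+1}}\geq\tfrac\mu2|\hat w_j|_{s_j}-Ce_j\geq2|\hat w_j|_{s_j}.
\]
Here we used that $e_j/A_n$ is small, see \eqref{eq_loss} below. So the amplitude stays at least $A_n$. It reaches $2\eps$ after $O(N)$ indices, and from then on all indices of the period are active. At the end $n'=n+N^2$ of the period we thus have $\rho_{n'}/K\leq s_{n'}\leq20K\rho_{n'}$. Consequently, the starting radius of the next period satisfies
\begin{equation}\label{eq_half}
\frac{s_{n'}}{40K^2}\leq\frac{\rho_{n'}}{2K}\leq\frac{s_{n'}}2\leq\frac{s_n}2.
\end{equation}
Since $\beta(\hat w_{n'},s)\geq1/2$ for all $s\leq s_{n'}$, the amplitude of $\hat w_{n'}$ at this new radius is at least $2A_{n'}$. By \eqref{eq_compare}, that of $w_{n'}$ is at least $A_{n'}$.

(d) \emph{Growth ratio.} Shrinking the radius does not decrease $\beta$, and multiplying the function by $\mu$ does not change it. So each index, and each restart, lowers $\beta$ by at most $Ce_j/A_n$. The total loss is bounded by
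\begin{equation}\label{eq_loss}
C\sum_{j\geq m}e_j+Ce^{CN}\sum_{j\geq m+N^2}e_j,
\end{equation}
which tends to zero as $m\to\infty$. In view of \eqref{eq_start}, this closes the induction for \eqref{eq_ind}.

Now \eqref{eq_half} gives $\rho_{m+lN^2}\leq2^{1-l}K\rho_m$ for all $l$, contradicting \eqref{eq_slow}. This proves the claim, and hence $\rho:=\lim\rho_j>0$.\\

\emph{Part 3: an interval of singularities.} By \eqref{eq_flat} and \eqref{eq_curv}, the points over $|y-y_\infty|\leq\rho/2$ at time $t_j$ become cylindrical and satisfy $(T-t)R\to1$, uniformly as $j\to\infty$. The same then holds on their worldlines for $t\in[t_j,t_{j+1}]$. Given a real $y$ with $|y-y_\infty|\leq\rho/4$, apply Lemma \ref{lem_back} to points over $y$ at the times $t_j$. We get a neck worldline $\gamma_y$ ending at time $T$, which for large $j$ lies over a point within $2\mu^{-j/2}$ of $y$ at time $t_j$. Since $(T-t)R\to1$ on a ball of fixed radius around $\gamma_y(t)$, Corollary \ref{cor_finite} shows that its singularity has $k=\infty$.\\

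\emph{Part 4: the tube closes up.} Let $Z$ be the set of neck worldlines that end at time $T$ in a singularity with $k=\infty$, and let $Z(t)\subset\M_t$ be the set of their locations at time $t$. By Lemma \ref{lem_back} and Corollary \ref{cor_finite}, every sequence in $Z$ subconverges to an element of $Z$. For all elements of $Z$ we can take the times in Part 1 from the single sequence $\{T-\mu^{-j}\}$.

We claim that for $t$ in this sequence close to $T$, no point has distance exactly $100\sqrt{T-t}$ from $Z(t)$. Otherwise, there are such points $p_i$ at times $t^i\to T$. Their distance is realized by worldlines $\gamma_i\in Z$, which subconverge to some $\gamma\in Z$. Use the above charts for $\gamma$. At a fixed late time $\gamma_i$ is close to $\gamma$, so for large $i$ it stays over $|y-y_\infty|\leq\rho/8$ from then on. Hence $p_i$ lies over some $y$ with $|y-y_\infty|\leq\rho/4$. But then it is within distance $10\sqrt{T-t^i}$ of $\gamma_y(t^i)\in Z(t^i)$, a contradiction.

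So the $100\sqrt{T-t}$-neighborhood of $Z(t)$ is a union of components of $\M_t$. By Lemma \ref{lem_back} it becomes uniformly cylindrical with $(T-t)R\to1$, and by properness it is compact. Each of its components evolves smoothly, with the same properties, until the next time in the sequence. Hence the component containing the original worldline is a collapsing tube.
\end{proof}

\subsection{Conclusion}

We can now assemble the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm_semi}]
Subconvergence and the criterion for ovals are Lemma \ref{lem_central}. If $x$ is a neck singularity of finite order, then the two bounds are Corollary \ref{cor_finite}. For infinite order they are vacuous. If $x$ is spherical, then for large $i$ the worldlines of all $x_i^l$ pass through one compact component of positive curvature. So $m=1$ and $x_i^1$ is spherical.
\end{proof}

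\begin{proof}[Proof of Corollary \ref{cor_ovals}]
Suppose there are infinitely many distinct singular points $x_i$ at bounded times, which either all have finite multiplicity, or lie in pairwise different collapsing tubes. We may assume that $x_i\to x$. If $\mult(x)<\infty$, then \eqref{eq_semi} fails for $x_i^l=x_{i+l}$ and $m>\mult(x)$. If $\mult(x)=\infty$, then by Proposition \ref{prop_tube} almost all $x_i$ lie in the collapsing tube of $x$, and so have infinite order. Both cases are contradictory.

By the proof of Lemma \ref{lem_central}, an oval as blowup limit would yield spherical singularities whose spherical scales tend to zero, hence infinitely many. So ovals do not occur, and all other $\kappa$-solutions are solitons.

It remains to check that every singular time $T$ carries a singular point. Take a blowup limit at points whose times tend to $T$. If it is round, then there are spherical singularities at times tending to $T$, and by finiteness there is one at time $T$. Otherwise, the limit contains $\eta$-cylindrical points for every $\eta>0$, and Lemma \ref{lem_back} yields a neck singularity at time $T$.
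\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bound}]
Suppose that (2) fails for some $V$, $T$ and $\delta$. Then there are flows $\M^i$ for which the number in question exceeds $i$. By the normalization, they are smooth with bounded curvature for a definite time. Restart them at a fixed small time and rescale by a fixed factor, adjusting $T$ accordingly. By Shi's estimates, the volume bound and Cheeger-Gromov compactness, we may then assume that the initial metrics are normalized and converge smoothly, and that $\M^i\to\M$.

Let $N_0$ be the sum of all finite multiplicities of singular points of $\M$ in $[0,T]$. It is finite by Corollary \ref{cor_ovals}. In $\M^i$ choose at most $N_0+1$ singular points in $[0,T]$ that do not descend from a $\delta$-tube and have total multiplicity greater than $N_0$. Along a subsequence their number is constant, and each of them converges. No limit has infinite order. Otherwise, by Proposition \ref{prop_tube}, the limiting worldline would pass through a $\delta/2$-tube, and the approximating worldlines would pass through $\delta$-tubes. Grouping the chosen points by their limits and summing \eqref{eq_semi}, we see that their total multiplicity is at most $N_0$. This is a contradiction.

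For (1), note that a collapsing tube is covered by canonical neighborhoods modelled on $S^2\times\R$ or its oriented $\mathbb{Z}_2$-quotient. So it is diffeomorphic to $S^2\times S^1$ or $\RP^3\#\RP^3$ \cite{Per2}, and it is a connected summand of the initial manifold. Under the assumption of (1) the limit flow $\M$ thus has no singularity of infinite order, and the same argument applies to all singular points. Finally, for spherical space forms the extinction time is bounded in terms of the initial width and scalar curvature, independently of the surgery parameters \cite{CM}. It is therefore uniformly bounded along the convergent sequence $\M^i$, and the argument applies on $[0,\infty)$.
\end{proof}

To finish, we show that tubes cannot be dropped from the statement.

\begin{prop}\label{prop_sharp}
On $S^2\times S^1$ and on $\RP^3\#\RP^3$ there are normalized metrics of uniformly bounded volume that develop arbitrarily many singular points of finite multiplicity within uniformly bounded time.
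\end{prop}

\begin{proof}
On $S^2\times(\R/20\pi\mathbb{Z})$ take $dz^2+f^2g_{S^2}$ with $f=10-\eta\cos(Nz/10)$, where $\eta=\eta(N)>0$ is small. The first singular time $T$ is uniformly bounded, since $R$ is uniformly positive. Let $s$ be arclength from $z=0$ and set $v=f_s$. In the coordinates $(s,t)$ the equations from \cite{AK} read
\[
v_t+Yv_s=v_{ss}+\frac{1-v^2}{f^2}\,v,\qquad Y=\partial_ts=\frac{2v}f+2\int_0^s\frac{v^2}{f^2}.
\]
By symmetry $v$ vanishes at the ends of the first half period, and by the maximum principle it is positive in between. The formula for $Y$ shows that the length of the half period never drops below its initial value $\pi/\theta$, where $\theta=N/10$.

Suppose the flow is a collapsing tube. Then the spherical sectional curvature $(1-v^2)/f^2$ is uniformly asymptotic to $1/(2(T-t))$. So $f^2/(2(T-t))\to1$ at the ends of the half period, and by monotonicity everywhere. Hence $v\to0$ and $fY\to0$ uniformly. On the other hand, on $[0,\pi/\theta]$ the function $\underline v=e^{-2\theta^2t}\sin^2(\theta s)$ satisfies
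\[
\underline v_t+Y\underline v_s-\underline v_{ss}\leq\tfrac12Y^2\underline v\leq\frac{1-v^2}{f^2}\,\underline v
\]
for $t$ close to $T$. By Hopf's lemma and comparison we get $v\geq c\underline v$ up to time $T$, for some $c>0$. This contradicts $v\to0$.

So there is a neck singularity of finite order at time $T$. Its $N$ translates stay a definite distance apart, and hence are distinct. The quotient by $(\omega,z)\mapsto(-\omega,-z)$ is a flow on $\RP^3\#\RP^3$ with at least $N/2$ such singularities.
\end{proof}

\end{document}
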